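\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\def\NN{{\mathbb N}}
\def\tht{\vartheta}
\def\eps{\varepsilon}
\def\ii{{\mathrm i}}
\def\lsim{\preccurlyeq}
\DeclareMathOperator{\mes}{mes}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\title[Exceptional $abc$-triples]{On the number of exceptional $abc$-triples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The equation $a+b=c$ is shown to have $O(X^{1/2+\eps})$ coprime solutions with $c\le X$ for which the largest square-free divisor of $abc$ is at most $c$. The best exponent previously known for the exceptional set in the $abc$-conjecture was $3/5$. Mazur's prediction for sums of powered numbers is also confirmed in a new range.
\end{abstract}

\maketitle

\section{Introduction}

Let $k(m)$ be the product of the primes that divide the non-zero integer $m$. With the $abc$-conjecture in mind, Mazur \cite{M} introduced the \emph{powered} numbers, defined by a condition $k(m)\le |m|^\tht$, and asked how often $a+b=c$ can be solved in coprime numbers of this kind. Br\"udern and Robert \cite{BR} determined the density of the powered numbers, as a prerequisite for the analytic study of such equations.

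Here we are concerned with the equation itself. For $\lambda>0$, let $N_\lambda(X)$ be the number of triples of coprime natural numbers with
\[
a+b=c\le X,\qquad k(abc)\le c^\lambda .
\]
The $abc$-conjecture asserts that $N_\lambda(X)$ is bounded when $\lambda<1$. For $1<\lambda\le3$, Mazur's heuristics predict that $N_\lambda(X)=X^{\lambda-1+o(1)}$.

A first upper bound comes from density alone. Two members $m,n$ of any such triple satisfy $k(m)k(n)\le X^{2\lambda/3}$, and they determine the third in at most three ways. Hence, by Rankin's trick,
\begin{equation}\label{trivial}
N_\lambda(X)\ll \sum_{m,n\ge1}\frac{X^{2\lambda/3}}{k(m)k(n)}\Big(\frac{X^2}{mn}\Big)^{\eps/2}\ll X^{2\lambda/3+\eps}.
\end{equation}
Kane \cite{K} proved that $N_\lambda(X)\ll X^{\lambda-1+\eps}+X^{1+\eps}$, and confirmed Mazur's prediction for $\lambda\ge2$. For $\lambda\le 1$, the first improvement of \eqref{trivial} was found by Browning, Lichtman and Ter\"av\"ainen, who replaced $2/3$ by $33/50$. Refinements by Li \cite{L} and by Bernert followed. The strongest results to date are those of Bernert, Browning, Lichtman and Ter\"av\"ainen \cite{BBLT}, namely
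\begin{equation}\label{known}
N_\lambda(X)\ll X^{3/5+\eps}\quad(\lambda<1),\qquad
N_\lambda(X)\ll X^{(23\lambda+3)/40+\eps}\quad(\lambda\le2).
\end{equation}
These authors expect that a substantial further gain needs new ideas. Our main result is a square root bound.

\begin{thm}\label{T1}
For every $\eps>0$ one has $N_1(X)\ll X^{1/2+\eps}$.
\end{thm}

In particular, for every $\lambda<1$, there are $O(X^{1/2+\eps})$ exceptions to the $abc$-conjecture up to $X$. This is of course still far from the conjectured truth.

We add two remarks on the proof. The first concerns the source of the saving. Write $b$ and $c$ as monomials $\prod x_v^{e_v}$, and let $q$ be a divisor of $a$ that is large but has small $k(q)$. There are few such $q$. The congruence $b\equiv c\bmod q$ can be detected by Dirichlet characters, and then an exponent $e_v$ merely replaces $\chi$ by $\chi^{e_v}$. This has almost no effect on a mean value over $\chi$. Consequently we save a square root in \emph{all} variables of $b$ and $c$ at once, whatever their exponents, even though $q$ is much smaller than $b$ and $c$. Apart from cases where cubes predominate, the only obstacle is a single prime that accounts for most of $k(a)$. We show that such primes are helpful when they occur in $b$ or $c$.

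The second remark concerns what is borrowed. The decomposition into monomials, and the differencing in Lemma \ref{L5}, are adapted from \cite{BBLT}. Lattice arguments like Lemma \ref{L2} are used in \cite{K} and \cite{BBLT}. Characters and H\"older's inequality have been applied to monomial congruences before, for example by Shparlinski \cite{S}. Our handling of products of Dirichlet polynomials follows the pattern familiar from primes in short intervals, see \cite{HB}.

\bigskip
The bounds \eqref{known} improve on \eqref{trivial} only when $\lambda>9/11$. Our method saves a fixed proportion of the exponent, however small $\lambda$ may be.

\begin{thm}\label{T2}
Let $0<\lambda\le2$ and $\eps>0$. Then $N_\lambda(X)\ll X^{4\lambda/7+\eps}$.
\end{thm}

This supersedes the second bound in \eqref{known} for all $\lambda$, and Kane's bound for $\lambda<7/4$. On taking $\lambda=3/m$, one finds that $a+b=c\le X$ has $O(X^{12/(7m)+\eps})$ solutions in coprime $m$-full numbers. For large $m$, Browning and Verzobio \cite{BV} had the exponent $2/m-1/m^2+O(m^{-5/2})$.

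Finally, we return to Mazur's question in its original form. For $\tht_1,\tht_2,\tht_3\in(0,1]$, let $S(X)$ be the number of triples of coprime non-zero integers with
\[
n_1+n_2+n_3=0,\qquad |n_j|\le X,\qquad k(n_j)\le|n_j|^{\tht_j}\quad(j=1,2,3).
\]
When $\tht_1+\tht_2+\tht_3>1$, the prediction is that
\begin{equation}\label{mazur}
S(X)=X^{\tht_1+\tht_2+\tht_3-1+o(1)}.
\end{equation}
Kane \cite{K} proved the lower bound in general, and the upper bound when $\tht_1+\tht_2+\tht_3\ge2$. We establish \eqref{mazur} in a region with non-empty interior on the other side of this threshold.

\begin{thm}\label{T3}
Suppose that $\tht_1\le\tht_2$, $\tht_1+\tht_2\le1$ and $2\tht_1+\tht_2+4\tht_3\ge5$. Then \eqref{mazur} holds.
\end{thm}

Examples are $(\frac12,\frac12,\frac78)$ and $(\frac25,\frac25,\frac{19}{20})$. In this region, $\tht_1+\tht_2+\tht_3$ takes every value between $5/3$ and $2$.

\section{Proof of Theorem \ref{T1}}

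We first count monomials in residue classes. From this we derive bounds for the number of triples with a prescribed multiplicative structure. These bounds are also used for Theorems \ref{T2} and \ref{T3}. We then show that one of them always suffices.

Fix $0<\eps<1/10$, put $K=\lceil1/\eps\rceil$, and let $X$ be large. Implicit constants may depend on $\eps$. We write $f\lsim g$ if $f\ll_\delta X^\delta g$ for every $\delta>0$. All moduli and ranges below are of size $X^{O(1)}$.

Let $q\in\NN$ and $T\ge1$, and put $Q=qT$. Consider the positive rationals whose numerator and denominator are coprime to $q$. A \emph{cell} is the set of those which lie in a given residue class modulo $q$ and have their logarithm in a given interval $[n/T,(n+1)/T)$ with $n\in\mathbb Z$. The product or quotient of two cells is covered by $O(1)$ cells.

Let $\Omega$ be the set of pairs $(\chi,t)$, where $\chi$ is a character modulo $q$ and $|t|\le T$. We give $\Omega$ the product of counting measure and Lebesgue measure. Two classical estimates are required. If $a_n\lsim1$ and $\frac12\le\sigma\le1$, then
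\begin{equation}\label{LV}
\mes\Big\{(\chi,t)\in\Omega:\Big|\sum_{n\asymp N}a_n\chi(n)n^{\ii t}\Big|\ge N^\sigma\Big\}
\lsim N^{2-2\sigma}+Q\min(N^{1-2\sigma},N^{4-6\sigma}).
\end{equation}
This combines the mean value theorem with Huxley's large values theorem \cite{H}; see \cite[Theorems 9.12 and 9.18]{IK}, or the summary in \cite[\S1]{CGL}. Further, by \cite[Theorem 10.1]{Mo}, for every $\delta>0$ and all $q,T\ge1$,
\begin{equation}\label{four}
\int_\Omega|L(\tfrac12+\ii t,\chi)|^4\ll_\delta Q^{1+\delta}.
\end{equation}
Both estimates pass from primitive characters to all characters on sorting by conductor. In \eqref{LV}, the condition $(n,q)=1$ is then absorbed into $a_n$.

\begin{lemma}\label{L1}
Let $r\ll1$, and let $e_1,\dots,e_r$ be integers with $1\le|e_j|\le K$. Let $Y_j\ge1$ and $P=Y_1\cdots Y_r$. Let $M$ be the number of tuples of natural numbers $y_j\asymp Y_j$, coprime to $q$, for which $y_1^{e_1}\cdots y_r^{e_r}$ lies in a given cell. Then
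\begin{equation}\label{M1}
M\lsim P^{1/2}+P^{11/16}Q^{-1/4}+PQ^{-1}.
\end{equation}
If $r\ge2$, one also has
\begin{equation}\label{M2}
M\lsim P^{1/2}+P(Y_1Y_2)^{-1/2}Q^{-1/3}+PQ^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Choose a smooth function $w\ge0$, with compact support in $(0,\infty)$, such that $w(y/Y_j)\ge1$ on the range of $y_j$. Put
\[
S_j(\chi,t)=\sum_y w(y/Y_j)\chi^{e_j}(y)y^{\ii e_jt}.
\]
The kernel $T^{-1}\int_{-T}^T(1-|t|/T)e^{\ii tu}\,dt$ is non-negative, and is $\gg1$ for $|u|\le1/T$. By orthogonality, it follows that
\begin{equation}\label{Mint}
M\lsim Q^{-1}\int_\Omega|S_1\cdots S_r|.
\end{equation}
The map $\chi\mapsto\chi^{e_j}$ has fibres of size $\lsim1$. Hence we may apply \eqref{LV} and \eqref{four} with $(\chi^{e_j},e_jt)$ in place of $(\chi,t)$.

Fix a small $\delta>0$. The pairs with $|t|\le X^\delta$ for which some $\chi^{e_j}$ is principal have measure $\lsim X^\delta$. They contribute $\lsim X^\delta P/Q$ to \eqref{Mint}. Let $\Omega_1$ be the rest of $\Omega$. With $\tilde w$ the Mellin transform of $w$, a shift of contour gives
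\[
S_j(\chi,t)=\frac1{2\pi\ii}\int_{(1/2)}L(z-\ii e_jt,\chi^{e_j})\tilde w(z)Y_j^z\,dz+O(1)\qquad\big((\chi,t)\in\Omega_1\big).
\]
Here the possible residue is $O(1)$ by the rapid decay of $\tilde w$. From \eqref{four} and H\"older's inequality we obtain
\begin{equation}\label{S4}
\int_{\Omega_1}|S_j|^4\lsim QY_j^2.
\end{equation}

Put $f(\sigma)=\min\{\frac53-\frac43\sigma,\frac{12}5(1-\sigma)\}$. We claim that whenever $Y_j\ge X^\delta$,
\begin{equation}\label{level}
\mes\{(\chi,t)\in\Omega_1:|S_j|\ge Y_j^\sigma\}\lsim Q^{f(\sigma)}\qquad(\tfrac12\le\sigma\le1).
\end{equation}
If $Y_j\ge Q^{1/2}$, then \eqref{S4} gives the bound $QY_j^{2-4\sigma}\le Q^{2-2\sigma}\le Q^{f(\sigma)}$. Otherwise we apply \eqref{LV} to two powers $S_j^l$, of length $N=Y_j^l$, where $l\ll_\delta1$. First choose $l$ with $Q^{2/3}\le N\le Q$. This gives the bound $QN^{1-2\sigma}\le Q^{5/3-4\sigma/3}$. Next choose $l$ with $Q^{4/5}\le N\le Q^{6/5}$. Then $N^{2-2\sigma}\le Q^{12(1-\sigma)/5}$. The same upper bound holds for $QN^{1-2\sigma}$ when $\sigma\le\frac34$, and for $QN^{4-6\sigma}$ when $\sigma\ge\frac34$. This proves \eqref{level}.

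Estimate the factors with $Y_j<X^\delta$ trivially. At each point of $\Omega_1$, let $\sigma\in[\frac12,1]$ be minimal such that $|S_j|\le CY_j^\sigma$ for all other $j$. Here $C\ge1$ is a constant with $|S_j|\le CY_j$ throughout. Split the range for $\sigma$ into $O(\log X)$ intervals of length at most $1/\log X$. By \eqref{level}, and since $\mes\Omega\ll Q$, we find that
\begin{equation}\label{prod}
\int_{\Omega_1}|S_1\cdots S_r|^\nu\lsim X^{O(\delta)}\max_{1/2\le\sigma\le1}P^{\nu\sigma}Q^{f(\sigma)}\qquad(\nu=1,2).
\end{equation}
The maximum is attained at $\sigma=\frac12$, $\frac{11}{16}$ or $1$, where $f$ takes the values $1$, $\frac34$ and $0$. Since $\delta$ is arbitrary, the case $\nu=1$ gives \eqref{M1}.

Now put $P'=P/(Y_1Y_2)$. The case $\nu=2$, applied to $S_3,\dots,S_r$ with $f(\sigma)\le\frac53-\frac43\sigma$, gives
\[
\int_{\Omega_1}|S_3\cdots S_r|^2\lsim X^{O(\delta)}(QP'+Q^{1/3}P'^2).
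\]
H\"older's inequality with exponents $4,4,2$, together with \eqref{S4}, yields \eqref{M2}.
\end{proof}

We record the exponent in \eqref{M1} as
\[
\Phi(s,\kappa)=\max\{\tfrac12s,\ \tfrac{11}{16}s-\tfrac14\kappa,\ s-\kappa\}\qquad(s,\kappa\ge0).
\]
Since $\frac{11}{16}s-\frac14\kappa\le\frac34\cdot\frac12s+\frac14(\frac32s-\kappa)$, we have
\begin{equation}\label{Phi}
\Phi(s,\kappa)\le\max\{\tfrac12s,\tfrac32s-\kappa\},\qquad\text{and}\qquad
\Phi(s,\kappa)=\tfrac12s\ \text{ if }\kappa\ge\tfrac34s.
\end{equation}

\begin{lemma}\label{L2}
A cell contains $O(1+Y/Q)$ integers $y\asymp Y$. If $1\le e\le K$, then the number of coprime pairs $y\asymp Y$, $z\asymp Z$ with $(y/z)^e$ in a given cell is $\lsim1+YZ/Q$.
\end{lemma}

\begin{proof}
The integers in question lie in a residue class modulo $q$ and in an interval of length $O(Y/T)$. This proves the first claim. For the second, the fraction $y/z$ lies in one of $\lsim1$ classes modulo $q$, and in an interval of length $O(Y/(ZT))$. Distinct fractions in the same class differ by $\gg q/Z^2$.
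\end{proof}

\medskip
We now turn to the triples. By a dyadic dissection, it suffices in all three theorems to count coprime non-zero integers with
\[
a+b+c=0,\qquad X/2<\max(|a|,|b|,|c|)\le X.
\]
The problem is now symmetric, and every statement below remains valid when $a,b,c$ are permuted.

Let $a_0$ be the product of the prime powers $p^e\,\|\,a$ with $e>K$. There are $O(X^{1/(K+1)})$ possibilities for $a_0$. For each $e\le K$, consider the primes $p$ with $p^e\,\|\,a$. Leave those exceeding $X^{1/16}$ on their own. Multiply the others together in increasing order, starting a new product whenever $X^{1/16}$ has been passed. This gives a factorisation
\[
|a|=a_0\prod_{v\in V_a}x_v^{e_v}
\]
with at most $17K$ \emph{variables} $x_v$. Their product divides $k(a)$, and each one exceeding $X^{1/8}$ is prime. We treat $b$ and $c$ in the same way, with disjoint index sets, and we identify a variable with its index.

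Sort the triples into $O(X^{3\eps})$ \emph{classes}. Within a class we fix the signs, the numbers $a_0,b_0,c_0$, the index sets and the exponents $e_v$. We also fix powers of two, written $X^{\xi_v}$, with $X^{\xi_v}\le x_v<2X^{\xi_v}$. We call $\xi_v$ the \emph{size} of $x_v$. Thus a variable of size greater than $\frac18$ is prime.

Fix a non-empty class, and write its cardinality as $Z=X^{D+\eps}$. Since $X$ is large, any estimate $Z\lsim X^E$ below implies that $D\le E$. For a set $J$ of variables, put
\[
\rho(J)=\sum_{v\in J}\xi_v,\qquad\Delta(J)=\sum_{v\in J}(e_v-1)\xi_v.
\]
Let $\alpha,\beta,\gamma$ be the values of $\rho$ at $V_a,V_b,V_c$, and put $\Lambda=\alpha+\beta+\gamma$. Then $X^\alpha\le k(a)$ and $X^\Lambda\le k(abc)$. Let $\alpha_e$ be the total size of the variables of $a$ with exponent $e$, and define $\beta_e$ likewise. Since $b$ and $c$ determine $a$, and since $|a|\le X$, we have
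\begin{equation}\label{basic}
D\le\beta+\gamma,\qquad\Delta(V_a)\le1-\alpha.
\end{equation}
For $J\subset V_a$ put $\kappa(J)=1-\sum_{v\in V_a\setminus J}e_v\xi_v$. Then
\begin{equation}\label{kappa}
\kappa(J)-\rho(J)=1-\alpha-\Delta(V_a\setminus J)\ge\Delta(J).
\end{equation}
In particular, $\kappa(J)\ge e\rho(J)$ if all exponents in $J$ are at least $e$. When $J$ is understood, we write $\rho$ and $\kappa$.

There are $O(X^\rho)$ choices for the values of the variables in $J$. Given these, put
\[
q=a_0\prod_{v\in J}x_v^{e_v},\qquad T=\frac{X}{a_0}\prod_{v\in V_a}X^{-e_v\xi_v}.
\]
Then $T\ge1$, $|a|\asymp X/T$ and $Q=qT\asymp X^\kappa$. We claim that
\begin{equation}\label{cell}
|b/c|\text{ lies in one of $O(1)$ cells.}
\end{equation}
Indeed, $bc$ is coprime to $q$, and $b\equiv-c\bmod q$. If $|a|\le X/4$ throughout the class, then $\log|b/c|\ll|a|/X\ll1/T$. Otherwise $T\ll1$, and $|b/c|$ is fixed up to a bounded factor. In either case, $\log|b/c|$ lies in an interval of length $O(1/T)$ that depends only on the class.

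\begin{lemma}\label{L3}
Let $J\subset V_a$ and $s=\beta+\gamma$. Then
\begin{align}
D&\le\rho+\Phi(s,\kappa),\label{A1}\\
D&\le\rho+\max\{\tfrac12s,\ s-\tfrac12(\beta_1+\beta_3)-\tfrac13\kappa,\ s-\kappa\}.\label{A2}
\end{align}
If $b$ and $c$ have variables of sizes $\eta$ and $\zeta$ with the same exponent, then also
\begin{equation}\label{A3}
D\le\rho+s-\min(\eta+\zeta,\kappa).
\end{equation}
\end{lemma}

\begin{proof}
Fix the variables in $J$ and use \eqref{cell}. Then \eqref{A1} follows from \eqref{M1}. For \eqref{A2}, use \eqref{M2}, with $y_1$ and $y_2$ the products of the variables of $b$ with exponent $1$ and $3$ respectively. This merging costs only a divisor function. For \eqref{A3}, fix all other variables of $b$ and $c$, and apply Lemma \ref{L2}.
\end{proof}

The next bound exploits a large prime in $b$ or $c$.

\begin{lemma}\label{L4}
Let $J\subset V_a$, and let $y$ be a variable of $b$ or $c$ of size $\eta>\frac18$. Let $W$ be a subset of $V_b$, or of $V_c$, with $y\notin W$ and $\sum_{v\in W}e_v\xi_v\le\kappa$. Put $w=\rho(W)$ and $u=\beta+\gamma-\eta-w$. Then
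\[
D\le\rho(J)+\max\big\{u,\ w+\max(0,\eta-\tfrac12\kappa)+\tfrac12\Phi(2u,\kappa)\big\}.
\]
\end{lemma}

\begin{proof}
Fix the variables in $J$, and consider only the triples in the class with these values. Write $|b/c|=(b_0/c_0)R_1R_2$, where $R_1$ is the monomial formed from $y$ and $W$, and $R_2$ is formed from the remaining variables. For a cell $\mathfrak c$, let $r_1(\mathfrak c)$ be the number of values of $y$ that occur with $R_1\in\mathfrak c$. Let $r_2(\mathfrak c)$ be the number of tuples of the remaining variables that occur with $R_2\in\mathfrak c$.

The integer $\prod_{v\in W}x_v^{e_v}$ is $O(Q)$. By Lemma \ref{L2} and the divisor bound, $y$ and the cell of $R_1$ therefore determine the variables in $W$ in $\lsim1$ ways. By \eqref{cell}, the cells of $R_1$ and $R_2$ determine each other in $O(1)$ ways. Now use $r_1\le1+\sqrt{r_1(r_1-1)}$ and Cauchy's inequality. The number of triples under consideration is
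\[
\lsim\sum_{\mathfrak c}r_2(\mathfrak c)+\Big(\sum_{\mathfrak c}r_1(\mathfrak c)(r_1(\mathfrak c)-1)\Big)^{1/2}\Big(\sum_{\mathfrak c}r_2(\mathfrak c)^2\Big)^{1/2}.
\]
The first sum is $O(X^u)$. The last is $\lsim X^{\Phi(2u,\kappa)}$, by \eqref{M1} applied to the quotient of two values of $R_2$. The middle sum involves pairs $y\ne y'$, and these are coprime because they are primes. Choose the two tuples of variables in $W$ in $O(X^{2w})$ ways. Lemma \ref{L2} then leaves $\lsim1+X^{2\eta-\kappa}$ pairs $y,y'$. The lemma follows on summing over the variables in $J$.
\end{proof}

Our last counting lemma exploits a large perfect power in $a$.

\begin{lemma}\label{L5}
Let $I\subset V_a$ be a non-empty set of variables with a common exponent $e\ge2$. Put $\xi=\rho(I)$, and let $J\subset V_a\setminus I$. Then
\[
D\le\max\{\alpha-\xi+\beta,\ \tfrac12(\alpha-\xi+\beta+E)\}
\]
holds with $E=2\gamma$, and with $E=\rho(J)+\Phi(2\gamma,\kappa)$. If $c$ has a variable of size $\zeta>\frac18$ with $\zeta\ge\frac12\gamma$, then it also holds with $E=\rho(J)+\max(\gamma,2\gamma-\kappa)$.
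\end{lemma}

\begin{proof}
Write $a=Ax^e$, where $x$ is the product of the variables in $I$. There are $O(X^{\alpha-\xi+\beta})$ pairs $(A,b)$. Cauchy's inequality gives
\[
Z^2\ll X^{\alpha-\xi+\beta}(Z+Z'),
\]
where $Z'$ counts pairs of distinct triples $(Ax^e,b,c)$ and $(Ax'^e,b,c')$ in the class. It suffices to show that $Z'\lsim X^E$.

For such a pair, $c'-c=A(x^e-x'^e)\ne0$. Given $c$ and $c'$, there are $\lsim1$ choices for the divisors $A$ and $x-x'$ of $c'-c$. Since $e\ge2$, there are then $O(1)$ choices for $x$, and $b$ is determined. So we only need to count the pairs $(c,c')$ that occur. Their number is $O(X^{2\gamma})$, which gives the first value of $E$.

Next fix the variables in $J$. Then $q\mid A$, and \eqref{cell} shows that $c/c'$ lies in one of $O(1)$ cells. The second value of $E$ follows from \eqref{M1}.

For the third, let $z$ and $z'$ be the values of the variable of size $\zeta$. By \eqref{M1} and \eqref{Phi}, the pairs with $z=z'$ number
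\[
\lsim X^{\zeta+\Phi(2\gamma-2\zeta,\kappa)}\le X^\gamma+X^{3\gamma-2\zeta-\kappa}.
\]
By Lemma \ref{L2}, those with $z\ne z'$ number $\lsim X^{2\gamma-2\zeta}(1+X^{2\zeta-\kappa})$. As $2\zeta\ge\gamma$, both counts are $\lsim X^\gamma+X^{2\gamma-\kappa}$.
\end{proof}

\medskip
Theorem \ref{T1} will follow once we show that $\Lambda\le1$ implies $D\le\frac12$. For the rest of this section we assume that
\[
\Lambda\le1,\qquad D>\tfrac12,
\]
and seek a contradiction. Put $\omega=\omega_a=1-\beta-\gamma$, and define $\omega_b$ and $\omega_c$ by symmetry. By \eqref{basic}, we have $\alpha\le\omega<\frac12$.

Call $J\subset V_a$ \emph{useful} if
\[
\rho\le\tfrac12\omega\qquad\text{and}\qquad\kappa-\rho\ge\tfrac12-\omega.
\]
By \eqref{kappa}, the second condition holds if $\Delta(J)\ge\frac12-\omega$, and also if $\Delta(V_a\setminus J)\le\frac12$. For a useful set, both $\rho+\frac12s$ and $\rho+s-\kappa$ are at most $\frac12$, where $s=1-\omega$. Hence \eqref{A1} forces
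\begin{equation}\label{useful}
4\rho-\kappa>\tfrac14(11\omega-3)\qquad\text{for every useful }J.
\end{equation}

When $\omega\ge\frac14$, call a variable $x_v$ of $a$ \emph{dominant} if
\begin{equation}\label{dom}
\xi_v>\tfrac12\omega\qquad\text{and}\qquad(e_v-2)\xi_v\ge\tfrac12-\omega.
\end{equation}
Such a variable is unique and prime, and it satisfies $e_v\ge3$ and $e_v\xi_v>\frac12$. If $e_v\ge4$, the second condition in \eqref{dom} follows from the first. Finally, call $a$ \emph{cubic} if $\alpha_3>\frac12\alpha$. This is the case if $a$ has a dominant variable with exponent $3$.

\begin{lemma}\label{L6}
Let $\omega\ge\frac14$, and suppose that every useful set has $\kappa<\rho\min(3,1/\omega)$. Then $a$ has a dominant variable. The supposition holds whenever $\omega\ge\frac13$.
\end{lemma}

\begin{proof}
If $\omega\ge\frac13$ and $\rho\le\frac12\omega$, then $(4-1/\omega)\rho\le2\omega-\frac12\le\frac14(11\omega-3)$. So the last claim follows from \eqref{useful}.

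We have $\alpha>\frac12\omega$, for otherwise $V_a$ is useful with $\kappa=1$, contrary to the supposition. Order the variables by decreasing exponent. Let $J_+$ be the longest initial segment with $\rho(J_+)\le\frac12\omega$. Let $v$ be the next variable, and let $J_-$ consist of the remaining ones. Then $\rho(J_-)<\frac12\omega$.

The set $J_+$ has $\kappa\ge\rho/\omega$. This is clear if $e_v\ge1/\omega$, and otherwise $\kappa\ge1-(\omega-\rho)/\omega=\rho/\omega$. Hence $J_+$ is not useful, so that
\[
\Delta(J_-)+(e_v-1)\xi_v>\tfrac12.
\]
Since $\alpha<\frac12$, it follows that $e_v\ge3$.

Suppose that $\xi_v\le\frac12\omega$. The set $\{v\}$ has $\kappa\ge3\rho$, so it is not useful. Thus $(e_v-1)\xi_v<\frac12-\omega$, and therefore $\Delta(J_-)>\omega\ge\frac12-\omega$. But then $J_-$ is useful, with $\kappa>\rho+\omega\ge3\rho$. This is impossible, so $\xi_v>\frac12\omega$.

If $v$ is not dominant, then $e_v=3$ and $\frac12\omega<\xi_v<\frac12-\omega$. This gives $\omega<\frac13$ and $\xi_v<\frac14$. Then $V_a\setminus\{v\}$ is useful, with $\kappa=1-3\xi_v\ge3(\omega-\xi_v)\ge3\rho$. This is again impossible.
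\end{proof}

\begin{lemma}\label{L7}
If $\omega\ge\frac27$, then $a$ has a dominant variable or is cubic.
\end{lemma}

\begin{proof}
By Lemma \ref{L6} we may suppose that $\omega<\frac13$. Let $U$ be the set of variables of $a$ with exponent at least $4$. Since $11\omega>3$, it follows from \eqref{useful} that no subset of $U$ is useful.

If $\rho(U)\le\frac12\omega$, we deduce that $\alpha_2+2\alpha_3=\Delta(V_a\setminus U)>\frac12$. Then $\alpha_3>\frac12-\omega>\frac12\omega$, and $a$ is cubic.

Suppose that $\rho(U)>\frac12\omega$ and that $a$ has no dominant variable. All members of $U$ then have size at most $\frac12\omega$. Hence some $J\subset U$ has $\frac14\omega\le\rho\le\frac12\omega$. Since $\Delta(J)\ge\frac34\omega\ge\frac12-\omega$, this set is useful, a contradiction.
\end{proof}

\begin{lemma}\label{L8}
Let $\beta\ge\gamma$. Suppose either that $\alpha_3>\frac14$, or that $a$ is cubic and $b$ has a dominant variable. Then
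\[
\alpha_3+\gamma<\tfrac12,\qquad\gamma<\alpha_3,\qquad\gamma<\tfrac14.
\]
\end{lemma}

\begin{proof}
Let $I$ be the set of variables of $a$ with exponent $3$, and put $\xi=\alpha_3$.

First let $\xi>\frac14$. It suffices to refute $\xi+\gamma\ge\frac12$. If this holds, then $\alpha-\xi+\beta\le\frac12$. Apply Lemma \ref{L5} with $J$ the set of variables whose exponent is neither $1$ nor $3$. Then $\rho=\alpha-\xi-\alpha_1$ and $\kappa=1-3\xi-\alpha_1\ge2\rho$. The quantity $E=\rho+\Phi(2\gamma,\kappa)$ is the maximum of three terms.

The first term is $\rho+\gamma\le\alpha-\xi+\beta\le\frac12$. For the second, note that $\gamma\le\frac12(1-\alpha)$ and that
\[
\rho-\tfrac14\kappa\le\min\{\tfrac12\rho,\ \alpha-\tfrac14\xi-\tfrac14\}\le\min\{\tfrac12\alpha-\tfrac18,\ \alpha-\tfrac5{16}\}.
\]
Hence
\[
\rho+\tfrac{11}8\gamma-\tfrac14\kappa\le\min\{\tfrac9{16}-\tfrac3{16}\alpha,\ \tfrac38+\tfrac5{16}\alpha\}\le\tfrac12,
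\]
as one sees by distinguishing $\alpha\ge\frac13$ from $\alpha<\frac13$. For the third term, use $2\xi\le1-\alpha$ and $\beta+2\gamma\le\frac32(1-\alpha)$. These give
\[
(\alpha-\xi+\beta)+(\rho+2\gamma-\kappa)=2\alpha-1+\xi+\beta+2\gamma\le1.
\]
Thus $D\le\frac12$, a contradiction.

Now let $\frac12\alpha<\xi\le\frac14$, and suppose that $b$ has a dominant variable. It suffices to refute $\xi\le\gamma$. Apply the last part of Lemma \ref{L5} with $J=V_a\setminus I$, and with $b$ and $c$ interchanged. This gives
\[
D\le\max\{\alpha-\xi+\gamma,\ \ \alpha-\xi+\tfrac12(\beta+\gamma),\ \ \alpha+\beta+\tfrac12(\gamma+\xi-1)\}.
\]
The first two terms are at most $\frac12\Lambda$. If $\xi\le\gamma$, the third is at most $\Lambda-\frac12$. Again $D\le\frac12$, a contradiction.
\end{proof}

\medskip
We complete the proof in three steps.

\smallskip
\emph{Step 1. If $\alpha\ge\beta\ge\gamma$, then $a$ and $b$ have dominant variables.}

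Since $\omega_a\ge\frac13$, Lemma \ref{L6} gives the claim for $a$. We have $\omega_b\ge\frac12(1-\alpha)>\frac14$, and by the same lemma we may suppose that $\omega_b<\frac13$.

If $\alpha\le\frac5{12}$, then $\omega_b\ge\frac7{24}>\frac27$ and $\gamma=1-\alpha-\omega_b>\frac14$. Lemma \ref{L8}, with $a$ and $b$ interchanged, shows that $b$ is not cubic. By Lemma \ref{L7}, it has a dominant variable.

Now let $\alpha>\frac5{12}$. The dominant variable of $a$ has $\xi_v>\frac5{24}$ and $(e_v-1)\xi_v<\frac7{12}$. Hence $e_v=3$, and $a$ is cubic. If $\alpha_3\le\frac14$, then the set $J$ of variables of $a$ with exponent neither $1$ nor $3$ is useful. It satisfies
\[
4\rho-\kappa\le2\rho\le2\Delta(J)\le2(1-\alpha-2\alpha_3)<2(1-2\alpha)<\tfrac13<\tfrac14(11\omega_a-3),
\]
contrary to \eqref{useful}. So $\alpha_3>\frac14$, and Lemma \ref{L8} gives $\gamma<\alpha_3$. Also $2\alpha-\alpha_1+\alpha_3\le\sum_{v\in V_a}e_v\xi_v\le1$, whence
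\[
\alpha_1+\alpha_3\ge2\alpha+2\alpha_3-1\ge2(\alpha+\gamma)-1.
\]
Apply \eqref{A2} with $a$ and $b$ interchanged. By the last display, a useful subset of $V_b$ with $\kappa\ge3\rho$ would give $D\le\frac12$. There is therefore no such subset, and Lemma \ref{L6} applies to $b$.

\smallskip
From now on, $\xi,\eta,\zeta$ denote the sizes of the dominant variables of $a,b,c$, when these exist, and $e_a,e_b,e_c$ denote their exponents. Put
\[
d_a=2\xi-\alpha,\qquad d_b=2\eta-\beta,\qquad d_c=2\zeta-\gamma.
\]
These numbers are positive. The inequality $(e_a-1)\xi\le1-\alpha$ can be written in either of the forms
\begin{equation}\label{margin}
(e_a+1)\xi\le1+d_a,\qquad(e_a+1)\alpha\le2-(e_a-1)d_a.
\end{equation}
We also note the identity
\begin{equation}\label{ident}
2\xi+2(\beta-\eta)+\gamma=\Lambda+d_a-d_b.
\end{equation}

\smallskip
\emph{Step 2. Each of $a,b,c$ has a dominant variable with exponent at least $4$, and $\omega_a,\omega_b,\omega_c\ge\frac27$.}

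Keep $\gamma$ as the smallest of $\alpha,\beta,\gamma$, but relabel $a$ and $b$ so that $d_a\le d_b$. In Lemma \ref{L4}, let $J$ consist of the dominant variable of $a$, let $y$ be that of $b$, and let $W=V_b\setminus\{y\}$. This is allowed because $\kappa\ge e_a\xi>\frac12>1-e_b\eta$. Here $u=\gamma\le\frac13$, so $\Phi(2u,\kappa)=u$ by \eqref{Phi}. We obtain
\[
2D\le\max\{2\xi+2\gamma,\ \ 2\xi+2(\beta-\eta)+\gamma,\ \ 2\beta+\gamma-(e_a-2)\xi\}.
\]
The second term is at most $1$ by \eqref{ident}. By \eqref{dom}, the third is at most $\beta+\frac12<1$. Hence $\xi+\gamma>\frac12$.

Lemma \ref{L8} now shows that $a$ is not cubic. Thus $e_a\ge4$, so $\xi\le\frac14$ and $\gamma>\frac14$. All of $\alpha,\beta,\gamma$ therefore exceed $\frac14$. By Lemma \ref{L8} again, neither $b$ nor $c$ is cubic. In particular $e_b\ge4$.

Suppose that $\omega_c<\frac27$. Then $\gamma<\frac27$ and $\xi>\frac3{14}$. It follows that $\alpha\le1-3\xi<\frac5{14}$, and so $d_b\ge d_a>\frac1{14}$. By \eqref{margin} for $b$, we get $\beta<\frac5{14}$. But then $\omega_c=1-\alpha-\beta>\frac27$, a contradiction.

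Thus $\omega_c\ge\frac27$, and Lemma \ref{L7} gives a dominant variable of $c$. Its exponent is at least $4$, as $c$ is not cubic. Finally, $\omega_a,\omega_b\ge\omega_c$ because $\gamma$ is smallest.

\smallskip
\emph{Step 3. The contradiction.}

We now have $\frac17<\xi,\eta,\zeta\le\frac14$. Relabel $a,b,c$ so that $d_a\le\min(d_b,d_c)$ and $e_b\le e_c$. Let $J$ consist of the dominant variable of $a$, so that $\kappa>\frac47$.

In Lemma \ref{L4} we may take for $y$ the dominant variable of either $b$ or $c$. For $W$ we may take the set of non-dominant variables of either $b$ or $c$. Twice the size of $y$ is less than $\kappa$. If $\xi+u\le\frac12$, then $u<\frac5{14}$ and $\kappa>\frac32u$, so that $\Phi(2u,\kappa)=u$. Hence, for each of these four choices,
\begin{equation}\label{alt}
\xi+u>\tfrac12\qquad\text{or}\qquad2\xi+2w+u>1.
\end{equation}
Take both $y$ and $W$ from $b$. The second alternative is excluded by \eqref{ident}, and so
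\begin{equation}\label{last}
\xi+\gamma>\tfrac12.
\end{equation}

If $e_b=e_c$, then \eqref{A3} gives
\[
D\le\xi+(\beta-\eta)+(\gamma-\zeta)=\tfrac12(\Lambda+d_a-d_b-d_c)<\tfrac12.
\]
Hence $e_c>e_b\ge4$. From \eqref{last} and \eqref{margin}, and since $d_c\ge d_a$, we find that
\[
\frac12<\frac{1+d_a}{e_a+1}+\frac{2-(e_c-1)d_a}{e_c+1}\le\frac1{e_a+1}+\frac2{e_c+1}.
\]
This forces $e_a=4$ and $e_c=5$, and then $e_b=4$.

As $e_a=e_b$, we may apply \eqref{A3} with $a$ and $c$ interchanged, and with $J$ consisting of the dominant variable of $c$. This gives $\zeta+(\alpha-\xi)+(\beta-\eta)>\frac12$. On subtracting from $\Lambda\le1$, we obtain
\[
\xi+\eta+\gamma-\zeta<\tfrac12.
\]
In view of \eqref{last}, it follows that $\zeta>\eta$.

Finally, use \eqref{alt} with $y$ taken from $c$ and $W$ from $b$. Then $w=\beta-\eta$ and $u=\eta+\gamma-\zeta$. We have just seen that $\xi+u<\frac12$. Moreover $u<\gamma$, so \eqref{ident} gives $2\xi+2w+u<1$. Both alternatives in \eqref{alt} fail, and this is the desired contradiction.

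Thus every class with $\Lambda\le1$ has at most $X^{1/2+\eps}$ members. Summing over the classes, and then over dyadic ranges, gives $N_1(X)\ll X^{1/2+4\eps}$. Since $\eps$ is arbitrary, Theorem \ref{T1} follows.

\section{Proof of Theorem \ref{T2}}

We keep the notation for classes, but drop the assumptions $\Lambda\le1$ and $D>\frac12$. Both remaining theorems are consequences of the next lemma.

\begin{lemma}\label{L9}
Let $\beta\ge\gamma$ and $s=\beta+\gamma$, and suppose that $\Lambda-1\le\theta<D$. Then every variable of $a$ with $e_v\ge2$ satisfies
\begin{equation}\label{small}
\xi_v\le1-\alpha\qquad\text{and}\qquad\xi_v<\alpha+\max\{\beta-\theta,\ s+\gamma-2\theta\}.
\end{equation}
If $\rho_0\ge2(s-\theta)$, and if all these variables have size at most $\rho_0$, then
\begin{equation}\label{large}
\max\{\rho_0+\tfrac12s,\ \tfrac12\rho_0+\tfrac{11}{16}s\}>\theta.
\end{equation}
\end{lemma}

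\begin{proof}
The first inequality in \eqref{small} follows from \eqref{basic}. The second is Lemma \ref{L5} with $I=\{v\}$ and $E=2\gamma$.

By \eqref{basic} we have $s>\theta$. By \eqref{kappa}, the set of all variables of $a$ with $e_v\ge2$ has $\kappa-\rho=1-\alpha\ge s-\theta$. Let $J$ be a minimal subset of it with $\kappa-\rho\ge s-\theta$. Every proper subset $J'$ of $J$ satisfies
\[
\rho(J')\le\Delta(J')\le\kappa(J')-\rho(J')<s-\theta.
\]
Either $J$ has at most one element, or it is the union of two proper subsets. In both cases $\rho(J)\le\rho_0$. Since $\kappa\ge2\rho$, the bound \eqref{A1} gives
\[
D\le\max\{\rho_0+\tfrac12s,\ \tfrac12\rho_0+\tfrac{11}{16}s,\ \theta\},
\]
and \eqref{large} follows.
\end{proof}

Consider a class with $\Lambda\le\lambda\le2$, labelled so that $\alpha\ge\beta\ge\gamma$. Put $\theta=\frac47\Lambda$, so that $\theta\ge\Lambda-1$, and suppose that $D>\theta$. Then $\frac47\Lambda<s\le\frac23\Lambda$. We also have $\beta\le\alpha=\Lambda-s$ and $\gamma\le\frac12s$. By \eqref{small}, the variables of $a$ with $e_v\ge2$ have size at most
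\[
\rho_0=\max\{\tfrac{10}7\Lambda-2s,\ \tfrac12s-\tfrac17\Lambda\}.
\]
Since $s\le\frac23\Lambda$, we have $\rho_0\ge\frac12s-\frac17\Lambda\ge2(s-\theta)$. However,
\begin{align*}
\rho_0+\tfrac12s&=\max\{\tfrac{10}7\Lambda-\tfrac32s,\ s-\tfrac17\Lambda\}\le\max\{\tfrac47,\tfrac{11}{21}\}\Lambda\le\theta,\\
\tfrac12\rho_0+\tfrac{11}{16}s&=\max\{\tfrac57\Lambda-\tfrac5{16}s,\ \tfrac{15}{16}s-\tfrac1{14}\Lambda\}\le\max\{\tfrac{15}{28},\tfrac{31}{56}\}\Lambda\le\theta.
\end{align*}
This contradicts \eqref{large}. Hence $D\le\frac47\lambda$ for every class, and summation proves Theorem \ref{T2}.

\section{Proof of Theorem \ref{T3}}

Put $s_0=\tht_1+\tht_2$, $\tau=1-\tht_3$ and $\theta=s_0-\tau$, so that $\theta$ is the exponent predicted in \eqref{mazur}. The hypotheses give
\begin{equation}\label{tau}
4\tau\le s_0+\tht_1-1\le\tfrac32s_0-1\le\tfrac12s_0.
\end{equation}
In particular $\theta>0$. Kane \cite{K} has shown that in this case $S(X)\gg X^\theta(\log X)^{-2}$. It remains to prove that $D\le\theta$ for every class of the triples counted by $S(X)$.

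Let $a=n_3$, and label $n_1,n_2$ as $b,c$ in such a way that $\beta\ge\gamma$. Then
\[
\alpha\le\tht_3,\qquad\beta\le\tht_2,\qquad\gamma\le\tht_1,\qquad s\le s_0,\qquad\Lambda-1\le\theta.
\]
Suppose that $D>\theta$. We have $\beta-\theta\le\tau-\tht_1$ and $s+\gamma-2\theta\le2\tau-\tht_2$, and both bounds are at most $2\tau-\tht_1$. Add the two inequalities in \eqref{small} and use \eqref{tau}. Every variable of $a$ with $e_v\ge2$ is then seen to satisfy
\[
\xi_v\le\tfrac12(1-\tht_1)+\tau\le\tfrac12s_0-\tau.
\]
Take $\rho_0=\frac12s_0-\tau$. By \eqref{tau} we have $\tau\le\frac18s_0$, so that $\rho_0\ge2\tau\ge2(s-\theta)$. Moreover,
\[
\rho_0+\tfrac12s\le s_0-\tau=\theta,\qquad
\tfrac12\rho_0+\tfrac{11}{16}s\le\tfrac{15}{16}s_0-\tfrac12\tau\le\theta.
\]
This contradicts \eqref{large}. Hence $S(X)\ll X^{\theta+4\eps}$, and Theorem \ref{T3} follows.

\end{document}
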